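\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\dos}{\mathcal{N}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ep}{\epsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Uniform Gaussian large deviations]{Uniform Gaussian large deviations\\ for products of random matrices}
\author{Claude}
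\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Hoeffding inequality for products of finitely many invertible matrices, chosen independently or by a finite Markov chain. It holds in every dimension, with no irreducibility and no gap assumption, and its constant is uniform on compact sets of data. We deduce that a perturbation of size $\delta$ changes the top Lyapunov exponent by at most $C\delta^{c\gamma}/\log(1/\delta)$, where $\gamma\ge0$ is the gap between the first two exponents. This modulus is optimal up to the constants. In particular a simple exponent is locally H\"older continuous, which answers a question of Duarte and Klein. For general compactly supported distributions, uniform large deviations and local weak-H\"older continuity both fail, even in dimension two with distinct exponents.
\end{abstract}

\maketitle

\section{Introduction and statements}

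Let $g_0,g_1,\ldots$ be independent invertible $d\times d$ matrices with a common, finitely supported law. By a theorem of Furstenberg and Kesten, $\frac1n\log\norm{g_{n-1}\cdots g_0}$ has a deterministic limit, the top Lyapunov exponent (LE). When $d=1$, Hoeffding's inequality bounds the probability of an $\ep$-deviation from this limit by $2e^{-c\ep^2n}$, with $c$ depending only on the size of $g_0^{\pm1}$. When $d\ge2$, the classical large deviation type (LDT) estimates come from a spectral gap. Their constants degenerate as the matrices approach a diagonalizable family, or as the first two exponents merge. Uniform constants, however, are what one needs to study the regularity of the LE.

P.~Duarte and S.~Klein \cite{DK} addressed this problem for $d=2$ and distinct exponents. Near a diagonalizable family they proved a uniform bound $e^{-n^b}$ for deviations of size $n^{-a}$, with small $a,b>0$. They deduced a weak-H\"older modulus of continuity, that is, one of the form $C\exp(-c\lvert\log\delta\rvert^{b})$. They asked whether the modulus is in fact H\"older, and they proposed Markov chains, higher dimensions and compactly supported laws as further problems.

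We show that Hoeffding's inequality itself holds uniformly, in all dimensions, over all finite irreducible Markov chains, and whether or not the exponents are distinct. We then determine the modulus of continuity of the LE, and we show that the results of \cite{DK} do not extend to compactly supported laws.

\subsection*{A case study}
Given $\gamma\ge0$ and a small $\delta\ge 0$, choose with equal probabilities one of the matrices
\begin{equation}\label{DH}
B^{\gamma,\delta}_\pm=\begin{bmatrix}1&\delta\\ \delta&e^{\pm1-\gamma}\end{bmatrix}.
\end{equation}
Products of this type describe the random field Ising chain \cite{DH}. For $\delta=0$ the exponents are $0$ and $-\gamma$. For $\delta=e^{-\ell}$, passing from one axis to the other costs $\ell$ in the logarithm of the norm. The diagonal entries need about $\ell^2$ steps to produce a fluctuation of that size. Before time $\ell^2$ the product therefore behaves like a diagonal one, and after time $\ell^2$ the cost $\ell$ is no larger than a Gaussian fluctuation. We will see that these two ranges meet in the same way for every cocycle.

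\subsection*{The setting}
A \emph{base} is a finite, strongly connected directed graph with vertex set $\V$ and edge set $\Sigma$, together with positive weights $p_\sigma$, $\sigma\in\Sigma$. Loops and multiple edges are allowed. The edge $\sigma$ goes from $\sigma^-$ to $\sigma^+$, and we require $\sum_{\sigma^-=x}p_\sigma=1$ for all $x\in\V$. Let $\Pp_x$ be the law of the random path starting at $x$. Its edges are $\omega_0,\omega_1,\ldots$ and its vertices are $x_0=x,x_1,\ldots$. A base with one vertex is a Bernoulli shift.

A \emph{cocycle} over a base is a family $A=(A_\sigma)\in\GL_d(\C)^\Sigma$; real cocycles are a special case. We write
\[
A^{(a,b)}=A_{\omega_{b-1}}\cdots A_{\omega_a},\qquad A^{(n)}=A^{(0,n)},\qquad \norm{A-B}=\max_\sigma\norm{A_\sigma-B_\sigma}.
\]
Let $\norm g=s_1(g)\ge\dots\ge s_d(g)$ denote the singular values of $g$. The Lyapunov exponents $L_j(A)=\lim\frac1n\log s_j(A^{(n)})$ exist $\Pp_x$-almost surely and do not depend on $x$.

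\begin{definition}
For an integer $M\ge2$, let $\Cc_d(M)$ be the class of $d$-dimensional cocycles, over arbitrary bases, such that
\[
\#\Sigma\le M,\qquad p_\sigma\ge 1/M,\qquad \norm{A_\sigma^{\pm1}}\le M\qquad(\sigma\in\Sigma).
\]
\end{definition}

Every compact set of cocycles and positive weights over a given graph lies in some $\Cc_d(M)$.

\subsection*{Statements}

\begin{theorem}\label{thm:ldt}
There is $c=c(d,M)>0$ such that for all $A\in\Cc_d(M)$, $x\in\V$, $1\le j\le d$, $n\ge1$ and $\ep>0$,
\[
\Pp_x\Big[\,\Big|\frac1n\log s_j(A^{(n)})-L_j(A)\Big|>\ep\Big]\le 2e^{-c\ep^2n}.
\]
\end{theorem}

In the terminology of \cite{DK}, every cocycle satisfies a uniform exponential LDT estimate. The rate $\ep^2n$ cannot be improved, already for $d=1$.

\begin{theorem}\label{thm:cont}
For $d\ge2$ there are $C,c>0$, depending only on $d$ and $M$, with the following properties.

\textup{(a)} Let $A,B\in\Cc_d(M)$ have the same base, let $\norm{A-B}\le\delta$ with $0<\delta\le\frac12$, and put $\gamma=L_1(A)-L_2(A)$. Then
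\begin{equation}\label{modulus}
|L_1(A)-L_1(B)|\le C\,\frac{\delta^{c\gamma}}{\log(1/\delta)}.
\end{equation}
For $j<d$ the same bound holds for $L_1+\dots+L_j$, with $\gamma=L_j(A)-L_{j+1}(A)$. For every $j\le d$ we have $|L_j(A)-L_j(B)|\le C/\log(1/\delta)$.

\textup{(b)} Within $\Cc_d(M)$, if the graph and the matrices are fixed and the weights change from $p$ to $p'$, each $L_j$ changes by at most $C\max_\sigma|p_\sigma-p'_\sigma|$.
\end{theorem}

Thus $L_1$ is H\"older continuous on a neighborhood of any cocycle where it is simple. The next result shows that \eqref{modulus} is optimal up to the values of $C$ and $c$, and that the finiteness of the alphabet cannot be dropped.

\begin{theorem}\label{thm:sharp}
\textup{(a)} There are absolute constants $C,c>0$ such that the cocycles \eqref{DH} satisfy, for $0\le\gamma\le\frac1{20}$ and $0<\delta\le e^{-20}$,
\[
L_1(B^{\gamma,\delta})-L_1(B^{\gamma,0})\ge c\,\frac{\delta^{C\gamma}}{\log(1/\delta)}.
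\]

\textup{(b)} Let the symbols be i.i.d.\ and uniform in $[0,1]^3$. There is a two-valued diagonal cocycle $A\colon[0,1]^3\to\SL_2(\R)$ with $L_1(A)>0$ and the following property. For every $L^\infty$-neighborhood of $A$ there is $c>0$ such that, for all large $n$, the neighborhood contains finitely valued $\SL_2(\R)$ cocycles $B,B'$ with
\[
\Pp\Big[\,\Big|\frac1n\log\norm{B^{(n)}}-L_1(B)\Big|>\frac1{10}\Big]\ge\frac c{n^2},\qquad
\norm{B-B'}_\infty\le2^{-n/15},\qquad L_1(B')-L_1(B)\ge\frac c{n^3}.
\]
\end{theorem}

\subsection*{Applications to mathematical physics}
Consider on $l^2(\Z,\C^m)$ the block Jacobi operator
\[
(H\psi)_n=-W_{n-1}^T\psi_{n-1}+V_n\psi_n-W_n\psi_{n+1}.
\]
Here the pairs $(V_n,W_n)$ of real $m\times m$ matrices are i.i.d.\ and take finitely many values, $V_n$ is symmetric and $W_n$ is invertible. Let $\dos$ be its density of states measure. Let $L_j(E)$, $1\le j\le 2m$, be the exponents of the transfer matrices
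\[
\begin{bmatrix}W_n^{-1}(V_n-E)&-W_n^{-1}\\ W_n^T&0\end{bmatrix}.
\]

\begin{theorem}\label{thm:ids}
There are $C,c>0$ such that for all $E\in\R$ and $0<r\le\frac12$,
\[
\dos([E-r,E+r])\le C\,\frac{r^{\,cL_m(E)}}{\log(1/r)}.
\]
In particular, the integrated density of states is H\"older continuous near every energy where $L_m>0$.
\end{theorem}

For $m=1$, weak-H\"older continuity was obtained in \cite{DK}. The case $m=2$ includes the operators associated with the XY spin chain in \cite{CS}, for finitely valued disorder.

\subsection*{Related results}
Exponential LDT estimates and local H\"older continuity under strong irreducibility and contraction go back to E.~Le Page \cite{LP82,LP89}. Uniform versions under weaker irreducibility assumptions are in \cite{DKbook,DK}, and R.~Aoun and C.~Sert \cite{AS} gave sub-Gaussian bounds in irreducible settings. P.~Barrientos and D.~Malicet \cite{BM} recently proved a bound $Ce^{-c\ep^2n}$ without irreducibility, for a fixed law with simple top exponent. Their constants depend on that law.

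Continuity of the LE for compactly supported laws is due to C.~Bocker and M.~Viana \cite{BV} for $d=2$, and to A.~Avila, A.~Eskin and M.~Viana \cite{AEV} in general. For $d=2$, E.~H.~Y.~Tall and M.~Viana \cite{TV} proved pointwise H\"older continuity at laws with simple spectrum, and pointwise log-H\"older continuity everywhere. Pointwise H\"older continuity of a simple top exponent in any dimension is due to Barrientos \cite{Ba}; see also \cite{BSTV}. Y.~Liu and M.~Viana \cite{LV} obtained a pointwise log-H\"older bound at semisimple laws with one-point spectrum. For two dimensional Markov cocycles see \cite{MV,Ta}.

These pointwise theorems allow infinite supports, but their constants depend on the reference law. Theorem~\ref{thm:cont} is uniform, and Theorem~\ref{thm:sharp}(b) shows that the H\"older bounds of \cite{TV,Ba} cannot be made locally uniform. Our proof uses none of these results, so it also gives a new proof of the theorem of \cite{AEV} over a fixed finite alphabet. We do not obtain explicit constants.

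That H\"older continuity can fail when $\gamma=0$ was shown in \cite{DKS}. The singularity in Theorem~\ref{thm:sharp}(a) is a known phenomenon: see \cite{DH}, and \cite{GGG,GG} for precise asymptotics under regularity assumptions on the disorder. Theorem~\ref{thm:cont}(b) complements the analyticity in the weights proved by Y.~Peres \cite{Pe} for simple exponents.

\subsection*{The proof structure}
The overall plan is taken from \cite{DK}. One compares a cocycle with a nearby reducible one for short times, and uses irreducibility for long times. We make both steps sharp, so that no range of times is left between them, and we argue by induction on $d$.

Section~\ref{sec:red} reduces upper deviations to a bound on a median. It also shows that a perturbation of size $e^{-\ell}$ is typically invisible for $c\ell^2$ steps. Section~\ref{sec:irr} measures irreducibility by a distance $e^{-\ell}$ to cocycles that preserve a bounded family of subspaces. Section~\ref{sec:esc} shows that any fixed vector then grows like the norm, up to a factor $e^{O(\ell)}$, at all times. Section~\ref{sec:bridge} joins the two ranges and proves the upper bound. Section~\ref{sec:low} derives the lower bound from the upper bound by a change of norms. The theorems are proved in Section~\ref{sec:proofs}.

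\section{Reduction to a median estimate}\label{sec:red}

From now on $C$ and $c$ are positive constants which may change from line to line. Unless stated otherwise they depend only on $d$ and $M$. We write $L=L_1$ and note that $|L|\le\log M$ on $\Cc_d(M)$.

Given a cocycle $A$, a vertex $x$ and a unit vector $v$, the pairs $z_n=(x_n,A^{(n)}v/\norm{A^{(n)}v})$ form a Markov chain starting at $z=(x,v)$. We denote its law by $\Pp_z$. A sequence $F_n=F_n(z;\omega_0,\dots,\omega_{n-1})$ with $F_0=0$ is \emph{subadditive} if
\[
F_{a+b}\le F_a+F_b\circ T^a,\qquad\text{where } F_b\circ T^a=F_b(z_a;\omega_a,\dots,\omega_{a+b-1}),
\]
and \emph{additive} if equality holds. For instance, $\log\norm{A^{(n)}}$ is subadditive and $\log\norm{A^{(n)}v}$ is additive. We put $F_N^*=\sup_{0\le n\le N}F_n$.

\begin{lemma}\label{restart}
Let $F$ be subadditive, $1\le N\le\infty$, $R>0$ and $0<\theta<1$. Assume that $F_1\le R$ and $\Pp_z[F_N^*>R]\le1-\theta$ for all $z$. Then, with $s=\theta/(4R)$, for all $z$ and $n$,
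\[
\EE_ze^{sF_N^*}\le2\qquad\text{and}\qquad \EE_ze^{sF_n}\le2^{1+n/N}.
\]
\end{lemma}

\begin{proof}
Let $\tau$ be the first time with $F_\tau>R$, so that $F_\tau\le2R$. If $F_N^*>2kR$ with $k\ge1$, then $\tau\le N$ and $F_N^*\circ T^\tau>2(k-1)R$. The strong Markov property and induction give $\Pp_z[F_N^*>2kR]\le(1-\theta)^k$. Thus $F_N^*/(2R)$ is stochastically dominated by a geometric variable of parameter $\theta$, and
\[
\EE_ze^{sF_N^*}\le\frac{\theta}{e^{-\theta/2}-1+\theta}\le2.
\]
For the second bound, cut $[0,n]$ into at most $1+n/N$ intervals of length at most $N$.
\end{proof}

\begin{lemma}\label{gauss}
Let $\xi\le2n\log M$ be a random variable such that $\EE e^{\kappa\xi/\sqrt N}\le K\,2^{n/N}$ for all integers $N\ge1$, where $\kappa>0$. Then $\Pp[\xi>r]\le Ke^{-cr^2/n}$ for all $r>0$, with $c=c(\kappa,M)$.
\end{lemma}

\begin{proof}
We may assume $r\le2n\log M$. Take $\sqrt N=\lceil 2n/(\kappa r)\rceil\le(2/\kappa+2\log M)\,n/r$. Markov's inequality gives $\Pp[\xi>r]\le Ke^{n/N-\kappa r/\sqrt N}\le Ke^{-\kappa r/(2\sqrt N)}$.
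\end{proof}

\begin{definition}
A cocycle $A$ has property $U(K)$ if for all $x\in\V$ and $n\ge1$,
\[
\Pp_x\Big[\max_{k\le n}\big(\log\norm{A^{(k)}}-kL(A)\big)>K\sqrt n\Big]\le\frac12.
\]
The \emph{maximal excess} of $A$ up to time $n$ is
\[
\mm_n(A)=\max_{0\le a\le b\le n}\big(\log\norm{A^{(a,b)}}-(b-a)L(A)\big)\ge0.
\]
\end{definition}

\begin{proposition}\label{maximal}
If $A\in\Cc_d(M)$ has property $U(K)$, then
\begin{equation}\label{maxeq}
\Pp_x[\mm_n(A)>r]\le Ce^{-cr^2/n}\qquad(x\in\V,\ n\ge1,\ r>0),
\end{equation}
with $C,c$ depending only on $K$ and $M$.
\end{proposition}

\begin{proof}
We may assume $K\ge2\log M$. Apply Lemma~\ref{restart} to $F_n=\log\norm{A^{(n)}}-nL(A)$, for every $N$, with $R=K\sqrt N$. Lemma~\ref{gauss} then gives $\Pp_x[F_n>r]\le2e^{-cr^2/n}$.

We pass to $\mm_n$ by the usual dyadic chaining. An integer interval is a union of non-overlapping dyadic intervals, with at most two of each length. For $2^k\le n$ put $u_k=n/2^k$, so that $\sum_ku_k^{-1/4}<7$. If $\mm_n(A)>r$, then for some $k$ one of the at most $u_k$ dyadic intervals of length $2^k$ in $[0,n]$ has excess greater than $ru_k^{-1/4}/14$. Hence
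\[
\Pp_x[\mm_n(A)>r]\le\sum_k2u_k\exp\big(-c\,u_k^{1/2}r^2/n\big).
\]
If $cr^2/n\ge1$, the sum is at most $Ce^{-cr^2/n}$. Otherwise \eqref{maxeq} is trivial.
\end{proof}

The next lemma is deterministic. Together with \eqref{maxeq}, it shows that a perturbation of size $e^{-\ell}$ is typically negligible for $c\ell^2$ steps.

\begin{lemma}\label{perturb}
There is $\ell_0=\ell_0(M)\ge2$ with the following property. Let $A,B\in\Cc_d(M)$ have the same base, with $\norm{A-B}\le e^{-\ell}$, $\ell\ge\ell_0$, and let $n\le\ell^3$. Along any path with $\mm_n(A)\le\ell/8$,
\[
\log\norm{B^{(a,b)}}\le(b-a)L(A)+\mm_n(A)+1\qquad(0\le a\le b\le n).
\]
If moreover $\log\norm{A^{(n)}}\ge nL(A)-\ell/8$, then $\big|\log\norm{B^{(n)}}-\log\norm{A^{(n)}}\big|\le2e^{-3\ell/8}\le 1$.
\end{lemma}

\begin{proof}
Substitute $B=A+(B-A)$ in $B^{(a,b)}$ and expand. There are at most $n^k$ terms with exactly $k$ factors $B-A$, and each contains $k+1$ possibly empty strings of factors $A$. Therefore, for large $\ell$,
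\[
e^{-(b-a)L(A)}\norm{B^{(a,b)}-A^{(a,b)}}\le\sum_{k\ge1}(nMe^{-\ell})^ke^{(k+1)\ell/8}\le e^{-\ell/2}.
\]
Both claims follow.
\end{proof}

\begin{lemma}\label{means}
For $A\in\Cc_d(M)$ put $\psi_n(x)=\EE_x\log\norm{A^{(n)}}$. Then $|\psi_n(x)-\psi_n(y)|\le C$ and $\psi_n(x)\ge nL(A)-C$ for all $n,x,y$.
\end{lemma}

\begin{proof}
The hitting time $\tau$ of $y$ satisfies $\EE_x\tau\le C$. Since $A^{(\tau,\tau+n)}A^{(\tau)}=A^{(n,n+\tau)}A^{(n)}$, the numbers $\log\norm{A^{(\tau,\tau+n)}}$ and $\log\norm{A^{(n)}}$ differ by at most $2\tau\log M$. Taking $\EE_x$ gives the first claim. By subadditivity, the stationary average of $\psi_n$ is at least $nL(A)$, which gives the second.
\end{proof}

\section{An irreducibility measurement}\label{sec:irr}

In this section and the next, $d\ge2$.

\begin{definition}
A cocycle $A$ is \emph{$q$-reducible} if there are $0<j<d$ and a nonempty set $\Oo$ of at most $q$ pairs $(y,W)$, with $y\in\V$ and $W\subset\C^d$ a subspace of dimension $j$, such that
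\[
(\sigma^+,W)\in\Oo\ \Longrightarrow\ (\sigma^-,A_\sigma^{-1}W)\in\Oo\qquad(\sigma\in\Sigma).
\]
\end{definition}

This property does not involve the weights. The following lemma is a finite time version of Furstenberg's argument \cite{Fu} that stationary measures do not charge subspaces. Much finer anti-concentration estimates for random walks on linear groups can be found in \cite{BB}.

\begin{lemma}\label{furst}
Let $\eta=1/(4M)$. There are integers $q\ge M$ and $n_0$, depending only on $d$ and $M$, with the following property. If $A\in\Cc_d(M)$ is not $q$-reducible, then for all $x,y\in\V$, all $v\ne0$ and all subspaces $W\ne\C^d$,
\[
\nu(y,W):=\frac1{n_0}\sum_{k=0}^{n_0-1}\Pp_x\big[x_k=y,\ A^{(k)}v\in W\big]\le\eta.
\]
\end{lemma}

\begin{proof}
Put $\beta=M^{-M-1}$ and $\eta_{d-1}=\eta$. For $j=d-1,\dots,1$ define $k_j=\lceil4/(\beta\eta_j)\rceil$ and $\eta_{j-1}=k_j^{-2}$. Let $q=M\max_jk_j$, and choose $n_0$ with $q\beta^{-q-1}/n_0\le\frac12\min_j\eta_j$.

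The stationary distribution $\pi$ of the base satisfies $\pi_y\ge M^{-M}$. The reversed weights $\bar p_\sigma=p_\sigma\pi_{\sigma^-}/\pi_{\sigma^+}$ are therefore at least $\beta$, and $\sum_{\sigma^+=y}\bar p_\sigma=1$. Fix $x,v$ and put $u(y,W)=\nu(y,W)/\pi_y$. Conditioning on the last edge gives
\begin{equation}\label{subharm}
u(y,W)\le\sum_{\sigma^+=y}\bar p_\sigma\,u(\sigma^-,A_\sigma^{-1}W)+\frac1{\beta n_0}.
\end{equation}
Let $a_j$ be the maximum of $u(y,W)$ over $y\in\V$ and $\dim W=j$. It is attained, since $u$ takes finitely many values, and $a_0=0$. Suppose that the conclusion fails. Then $a_{d-1}>\eta_{d-1}$. Let $j\ge1$ be the least index with $a_j>\eta_j$.

Call a pair $(y,W)$ \emph{heavy} if $\dim W=j$ and $u(y,W)\ge\eta_j/2$. For distinct $j$-dimensional subspaces we have $\nu(y,W\cap W')\le a_{j-1}\le\eta_{j-1}$. If there were $k_j$ heavy pairs over one vertex, Bonferroni's inequality would give
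\[
1\ge k_j\frac{\beta\eta_j}2-\binom{k_j}2\eta_{j-1}\ge\frac32.
\]
So there are at most $q$ heavy pairs.

Start from a pair with $u=a_j$. Let $\Oo_i$ be the set of pairs reached from it by at most $i$ moves $(\sigma^+,W)\mapsto(\sigma^-,A_\sigma^{-1}W)$. By \eqref{subharm}, one move turns a deficit $a_j-u=b$ into a deficit at most $b/\beta+1/(\beta^2n_0)$. On $\Oo_q$ the deficit is thus at most $q\beta^{-q-1}/n_0\le\eta_j/2$. Hence all pairs in $\Oo_q$ are heavy and $\#\Oo_q\le q$. It follows that $\Oo_i=\Oo_{i+1}$ for some $i<q$, so $A$ is $q$-reducible.
\end{proof}

We fix these values of $q$ and $n_0$. We will use the {\L}ojasiewicz inequality \cite[Corollary 2.6.7]{BCR}: if $f,g$ are continuous semialgebraic functions on a compact semialgebraic set and $f^{-1}(0)\subset g^{-1}(0)$, then $|g|^k\le C|f|$ for some $k\ge1$ and $C>0$.

\begin{proposition}\label{loj}
Let $B\in\Cc_d(M)$ not be $q$-reducible. There is a $q$-reducible $D\in\Cc_d(M)$, over the same base, such that with
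\[
\ell=\max\{1,\ \log(1/\norm{B-D})\}
\]
one has, for all $x,y\in\V$ and all unit vectors $v,w$,
\begin{equation}\label{anti}
\frac1{n_0}\sum_{k=0}^{n_0-1}\Pp_x\big[x_k=y,\ |\langle B^{(k)}v,w\rangle|<e^{-C_0\ell}\big]\le\frac1{4M}.
\end{equation}
Here $C_0$ depends only on $d$ and $M$.
\end{proposition}

\begin{proof}
There are finitely many graphs with at most $M$ edges, so we may fix one. The cocycles over it with $\norm{A_\sigma^{\pm1}}\le M$ form a compact semialgebraic set $\mathcal K$. For a path $\xi$, let $A_\xi$ and $p_\xi$ be the products of the matrices and of the weights along $\xi$.

Consider sets $\mathcal E$ of paths of length less than $n_0$ with a common initial vertex and a common final vertex. Call $\mathcal E$ \emph{large} if $\sum_{\xi\in\mathcal E}p_\xi>\eta n_0$ for some choice of weights bounded below by $1/M$. There are finitely many large sets, and at least one because $\eta<1/\#\V$. The function
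\[
\iota(A)=\min_{\mathcal E\text{ large}}\ \min_{\norm v=\norm w=1}\ \max_{\xi\in\mathcal E}|\langle A_\xi v,w\rangle|
\]
is continuous and semialgebraic on $\mathcal K$. Its zero set $\mathcal Z$ contains the identity cocycle. By Lemma~\ref{furst} with $W=w^\perp$, every element of $\mathcal Z$ is $q$-reducible.

Let $D$ be a point of $\mathcal Z$ closest to $B$. The {\L}ojasiewicz inequality gives $\iota(B)\ge c\norm{B-D}^{C}\ge e^{-C_0\ell}$. By the definition of $\iota$, the paths $\xi$ from $x$ to $y$ of length less than $n_0$ with $|\langle B_\xi v,w\rangle|<\iota(B)$ do not form a large set. This implies \eqref{anti}.
\end{proof}

\section{Escape from slow directions}\label{sec:esc}

Let $B$ and $\ell$ be as in Proposition~\ref{loj}. The amount by which a unit vector $v$ lags behind the norm is
\[
\Delta_n=\log\norm{B^{(n)}}-\log\norm{B^{(n)}v}\ge0.
\]
This sequence is subadditive, and $|\Delta_{n+1}-\Delta_n|\le2\log M$.

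\begin{proposition}\label{escape}
For all $z=(x,v)$ and all $n$,
\begin{align}
\EE_z\Delta^*_\infty&\le C\ell,\label{lag}\\
\big|\EE_z\log\norm{B^{(n)}v}-nL(B)\big|&\le C\ell.\label{drift}
\end{align}
\end{proposition}

\begin{proof}
Put $R=C_0\ell+3n_0\log M$. We first show that
\begin{equation}\label{onetime}
\Pp_z[\Delta_n>R]\le\tfrac14\qquad\text{for all $n$ and $z$}.
\end{equation}
For a matrix $X$, let $w(X)$ be a most expanded unit vector, so that $\norm{Xu}\ge\norm X\,|\langle u,w(X)\rangle|$ for all $u$. Let $k<n_0$ and $X=B^{(k,k+n)}$. If $|\langle B^{(k)}v,w(X)\rangle|\ge e^{-C_0\ell}$, then $\Delta_{n+k}\le C_0\ell+k\log M$, and hence $\Delta_n\le R$. Given $x_k=y$, the matrix $X$ is independent of the first $k$ edges, and its law $\mu_y$ does not depend on $k$. Therefore
\[
\Pp_z[\Delta_n>R]\le\sum_{y\in\V}\int\Pp_x\big[x_k=y,\ |\langle B^{(k)}v,w(X)\rangle|<e^{-C_0\ell}\big]\,d\mu_y(X).
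\]
Averaging over $k<n_0$ and using \eqref{anti} gives \eqref{onetime}.

Next we show that a large lag tends to persist. Let $\tau$ be the first time with $\Delta_\tau>2R$, and let $u=w(B^{(\tau)})$. On $\{\tau\le n\}$, condition on the path up to time $\tau$ and apply \eqref{onetime} to the direction of $B^{(\tau)}u$. With conditional probability at least $\frac34$,
\[
\norm{B^{(n)}}\ge\norm{B^{(\tau,n)}B^{(\tau)}u}\ge e^{-R}\norm{B^{(\tau,n)}}\,\norm{B^{(\tau)}}.
\]
Since $\norm{B^{(n)}v}\le\norm{B^{(\tau,n)}}\norm{B^{(\tau)}v}$, this implies $\Delta_n\ge\Delta_\tau-R>R$. So $\frac34\Pp_z[\tau\le n]\le\frac14$ for all $n$, that is, $\Pp_z[\Delta_\infty^*>2R]\le\frac13$. Lemma~\ref{restart} with $N=\infty$ now gives \eqref{lag}.

Finally let $\phi_n(z)=\EE_z\log\norm{B^{(n)}v}$. By \eqref{lag}, $|\phi_n(x,v)-\psi_n(x)|\le C\ell$. Hence $\phi_n/n\to L(B)$, and by Lemma~\ref{means} the oscillation of $\phi_n$ is at most $C\ell$. Additivity gives $\inf\phi_n\le\phi_{kn}/k\le\sup\phi_n$. Letting $k\to\infty$ shows that $\inf\phi_n\le nL(B)\le\sup\phi_n$, which proves \eqref{drift}.
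\end{proof}

\section{The bridging argument}\label{sec:bridge}

\begin{theorem}\label{upper}
There is $K=K(d,M)$ such that every cocycle in $\Cc_d(M)$ has property $U(K)$. Consequently \eqref{maxeq} holds on $\Cc_d(M)$, with constants depending only on $d$ and $M$.
\end{theorem}

We need one lemma for long times and one for reducible cocycles.

\begin{lemma}\label{long}
Let $F$ be additive. Assume that for all $z$ we have $|\EE_zF_n|\le R$ for all $n$, and $\EE_zF_n^2\le R^2$ for $n\le N$. Then for all $z$ and $n$,
\[
\Pp_z\big[F_n^*>8R\sqrt{1+n/N}\,\big]\le\tfrac14.
\]
\end{lemma}

\begin{proof}
Write $F_n$ as a sum of at most $1+n/N$ increments $\xi_i$ over consecutive intervals of length at most $N$. Then $\EE_z\xi_i^2\le R^2$. By the Markov property, $|\EE_z(\xi_i\sum_{k>i}\xi_k)|\le R\,\EE_z|\xi_i|\le R^2$. Hence $\EE_zF_n^2\le3(1+n/N)R^2$.

With $r=4R\sqrt{1+n/N}$, it follows that $\Pp_z[|F_k|>r]\le\frac3{16}$ for all $k\le n$ and all $z$. Stopping when $F$ first exceeds $2r$, as in Ottaviani's inequality, we get $\frac{13}{16}\Pp_z[F_n^*>2r]\le\Pp_z[F_n>r]\le\frac3{16}$.
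\end{proof}

\begin{lemma}\label{reducible}
Assume Theorem~\ref{upper} in all dimensions less than $d$, for all $M$. Then every $q$-reducible $D\in\Cc_d(M)$ has property $U(C)$.
\end{lemma}

\begin{proof}
Let $\Oo$ and $j$ be as in the definition of $q$-reducibility, and put $\Oo_y=\{W:(y,W)\in\Oo\}$. Each $D_\sigma^{-1}$ maps $\Oo_{\sigma^+}$ injectively into $\Oo_{\sigma^-}$. By strong connectivity these maps are bijections.

Form the graph with vertex set $\Oo$ which has, for each $\sigma$ and $W\in\Oo_{\sigma^-}$, an edge of weight $p_\sigma$ from $(\sigma^-,W)$ to $(\sigma^+,D_\sigma W)$. A cycle of the base through $y$ permutes $\Oo_y$, so every new edge lies on a cycle. Any connected component of the new graph is therefore a base, with at most $qM$ edges. It covers the original base, and paths lift to it with the same probabilities.

At each of its vertices $(y,W)$ choose an orthonormal basis whose first $j$ vectors span $W$. In these bases the lift of $D$ is block upper triangular, with diagonal blocks $D'\in\Cc_j(qM)$ and $D''\in\Cc_{d-j}(qM)$. Clearly $\lambda:=\max\{L(D'),L(D'')\}\le L(D)$. The upper right block of $D^{(k)}$ has the form $\sum_{i<k}(D')^{(i+1,k)}G_i\,(D'')^{(i)}$ with $\norm{G_i}\le M$. Thus for $k\le n$,
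\[
\log\norm{D^{(k)}}\le k\lambda+\mm_n(D')+\mm_n(D'')+\log(2+nM^2).
\]
By \eqref{maxeq} for $D'$ and $D''$, the last three terms add up to at most $C\sqrt n$ with probability at least $\frac12$. This proves the lemma. Letting $n\to\infty$, it also gives the familiar identity
\begin{equation}\label{maxblocks}
L(D)=\max\{L(D'),L(D'')\}.\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{upper}]
We use induction on $d$, for all $M$ simultaneously. For $B\in\Cc_d(M)$ let
\[
F_n=\log\norm{B^{(n)}v}-nL(B),\qquad\text{so that}\qquad \log\norm{B^{(n)}}-nL(B)=F_n+\Delta_n.
\]
If $d=1$, then $\Delta_n=0$ and $F_n$ has stationary mean zero. So $|\EE_zF_n|\le C$ by Lemma~\ref{means}, and Lemma~\ref{long} with $N=1$ gives $U(C)$.

Let $d\ge2$. By Lemma~\ref{reducible} we may assume that $B$ is not $q$-reducible. Take $D$ and $\ell$ from Proposition~\ref{loj} and put $\lambda=L(D)$. By \eqref{lag},
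\begin{equation}\label{lag2}
\Pp_z[\Delta_\infty^*>C\ell]\le\tfrac14.
\end{equation}
By Lemma~\ref{reducible}, $D$ satisfies \eqref{maxeq}. The positive part of $\log\norm{D^{(n)}}-n\lambda$ therefore has mean at most $C\sqrt n$, and by Lemma~\ref{means} so does its negative part. Hence there is $K_1=K_1(d,M)\ge1$ such that the event
\[
\Omega_n=\big\{\mm_n(D)\le K_1\sqrt n,\ \ \log\norm{D^{(n)}}\ge n\lambda-K_1\sqrt n\big\}
\]
satisfies $\Pp_x(\Omega_n)\ge\frac34$ for all $x$ and $n$.

If $\ell\le\max\{\ell_0,8K_1\}$, then $U(C)$ follows from \eqref{drift}, \eqref{lag2} and Lemma~\ref{long} with $N=1$. Assume the contrary. Then $\norm{B-D}=e^{-\ell}$, and we put
\[
N=\big\lfloor(\ell/(8K_1))^2\big\rfloor,\qquad\text{so that}\qquad c\ell^2\le N\le\ell^2.
\]
For $n\le N$, Lemma~\ref{perturb} shows that on $\Omega_n$, for all $0\le a\le b\le n$,
\begin{equation}\label{shadow}
\log\norm{B^{(a,b)}}\le(b-a)\lambda+K_1\sqrt n+1,\qquad \log\norm{B^{(n)}}\ge n\lambda-K_1\sqrt n-1.
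\end{equation}

\emph{The scale $N$.} With probability at least $\frac12$, both $\Omega_N$ and $\Delta_\infty^*\le C\ell$ hold. In that case \eqref{shadow} and the inequalities
\[
\norm{B^{(N)}v}\big/\norm{B^{(k,N)}}\le\norm{B^{(k)}v}\le\norm{B^{(k)}}
\]
give $\big|\log\norm{B^{(k)}v}-k\lambda\big|\le C\ell$ for all $k\le N$. This is true for every starting point $z$. Applying Lemma~\ref{restart} to the two additive sequences $\pm(\log\norm{B^{(k)}v}-k\lambda)$, we obtain
\[
\EE_z\big(\log\norm{B^{(k)}v}-k\lambda\big)^2\le C\ell^2\qquad(k\le N).
\]
Comparing with \eqref{drift} at time $N$ gives
\begin{equation}\label{meet}
N\,|L(B)-\lambda|\le C\ell,\qquad\text{and hence}\qquad \EE_zF_k^2\le C\ell^2\quad(k\le N).
\end{equation}

\emph{Scales $n\le N$.} By \eqref{meet}, $n|L(B)-\lambda|\le Cn/\sqrt N\le C\sqrt n$. So \eqref{shadow} gives the bound required by $U(C)$, on an event of probability at least $\frac34$.

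\emph{Scales $n>N$.} By \eqref{drift} and \eqref{meet}, Lemma~\ref{long} applies with $R=C\ell\le C\sqrt N$. It gives $\Pp_z[F_n^*>C\sqrt n]\le\frac14$. Since $\ell\le C\sqrt n$, this and \eqref{lag2} give the bound required by $U(C)$.
\end{proof}

\section{Lower deviations}\label{sec:low}

An \emph{invariant subbundle} of $A$ is a family of subspaces $(W_y)_{y\in\V}$ with $A_\sigma W_{\sigma^-}=W_{\sigma^+}$ for all $\sigma$. We call $A$ \emph{irreducible} if it has only the two trivial ones.

We now construct norms in which every vector grows at the top rate, in the sense of a given fractional moment. These norms may be very far from the standard one. What matters is that the cocycle stays bounded in them, so that Theorem~\ref{upper} still applies. Homogeneous eigenfunctions like the one below are a standard tool \cite{GL}, and diagonal rescalings of a similar kind appear in \cite{Bo}. The choice of norm is in the spirit of Ribet's lemma on invariant lattices \cite{Ri}.

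\begin{proposition}\label{norms}
Let $A\in\Cc_d(M)$ be irreducible and $0<t\le1$. There are Hermitian norms $\norm\cdot_y$, $y\in\V$, such that for all $\sigma,x,v,n$,
\begin{gather}
c\norm v_{\sigma^-}\le\norm{A_\sigma v}_{\sigma^+}\le C\norm v_{\sigma^-},\label{bounded}\\
\EE_x\norm{A^{(n)}v}_{x_n}^t\ge c\,e^{tnL(A)}\norm v_x^t.\label{grow}
\end{gather}
The constants do not depend on $t$.
\end{proposition}

\begin{proof}
\emph{An eigenfunction.} Consider the families $h=(h_y)$ of functions $\C^d\to[0,\infty)$ with
\[
h_y(u+v)\le h_y(u)+h_y(v),\qquad h_y(av)=|a|^th_y(v),\qquad \sum_{y,i}h_y(\mathbf e_i)=1,
\]
where $(\mathbf e_i)$ is the standard basis. They satisfy $|h_y(u)-h_y(v)|\le\norm{u-v}^t$. So they form a nonempty compact convex set for uniform convergence on the unit sphere. Put
\[
(Qh)_x(v)=\sum_{\sigma^-=x}p_\sigma h_{\sigma^+}(A_\sigma v).
\]
Then $Qh\ne0$. Schauder's fixed point theorem, applied to $Q$ followed by normalization, gives $h$ and $\Lambda>0$ with $Qh=\Lambda h$.

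The zero sets $W_y$ of $h_y$ are subspaces with $A_\sigma W_{\sigma^-}\subset W_{\sigma^+}$. By strong connectivity they form an invariant subbundle, so they are zero. Thus $h_y$ is comparable to $\norm\cdot^t$, with constants that we do not control. From
\begin{equation}\label{eigen}
\EE_xh_{x_n}(A^{(n)}v)=\Lambda^nh_x(v)
\end{equation}
we get $\Lambda=\lim(\EE_x\norm{A^{(n)}}^t)^{1/n}$. Hence $e^{tL(A)}\le\Lambda\le M$, the lower bound by Jensen's inequality. In particular $h_{\sigma^+}(A_\sigma v)\le M^2h_{\sigma^-}(v)$.

\emph{A first Hermitian norm.} Choose vectors $f_1,\dots,f_d$ in the compact set $\{h_y=1\}$ that maximize $|\det(f_1,\dots,f_d)|$. For $v=\sum a_if_i$, maximality and subadditivity give $\max|a_i|^t\le h_y(v)\le\sum|a_i|^t$. So $|v|_y=(\sum|a_i|^2)^{1/2}$ satisfies
\[
d^{-1}|v|_y^t\le h_y(v)\le d\,|v|_y^t,\qquad |A_\sigma v|_{\sigma^+}\le\alpha|v|_{\sigma^-},\quad\text{where }\alpha=(dM)^{2/t}.
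\]

\emph{Rescaling.} For each $y$ choose a $|\cdot|_y$-orthonormal basis which is orthogonal for the standard inner product. List all these $d\,\#\V$ vectors in order of their standard lengths $w_1\le w_2\le\cdots$. Define
\[
w_1'=1,\qquad w'_{k+1}/w'_k=\min\{w_{k+1}/w_k,\ \alpha\}.
\]
Then $1\le w_k'\le\alpha^{dM}$, and $w_k'/w_l'\le\max\{w_k/w_l,\,1/\alpha\}$ for all $k,l$. The last inequality is clear for $k\ge l$. For $k<l$, either no ratio between $k$ and $l$ was changed, or $w_l'/w_k'\ge\alpha$.

Let $\norm\cdot_y$ be the norm for which the chosen basis at $y$ is orthogonal, with lengths $w'_k$. Then $|v|_y\le\norm v_y\le\alpha^{dM}|v|_y$. Since $\alpha^t=(dM)^2$, we get $c\norm v_y^t\le h_y(v)\le C\norm v_y^t$. Now \eqref{eigen} gives \eqref{grow}.

Let $g$ be the entry of $A_\sigma$, in the chosen bases, in the row of vector $k$ and the column of vector $l$. Then $|g|\le\alpha$ and $|g|w_k/w_l\le M$, so $|g|w_k'/w_l'\le M$. Thus $A_\sigma$ has norm at most $dM$ for the new norms.

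It remains to bound the inverses. Write the matrices in orthonormal bases for the new norms. Every edge lies on a cycle of length at most $M$. The determinant of the product around this cycle does not depend on the bases, so its modulus is at least $M^{-dM}$. Each factor has determinant of modulus at most $(dM)^d$, and hence at least $c$. This gives the lower bound in \eqref{bounded}.
\end{proof}

\begin{theorem}\label{lower}
For all $A\in\Cc_d(M)$, $x\in\V$, $n\ge1$ and $r>0$,
\[
\Pp_x\big[\log\norm{A^{(n)}}<nL(A)-r\big]\le Ce^{-cr^2/n}.
\]
\end{theorem}

\begin{proof}
If $A$ has a nontrivial invariant subbundle, it is block triangular in suitable orthonormal bases, over the same base. By \eqref{maxblocks} one of the diagonal blocks has the same top exponent, and its products have norm at most $\norm{A^{(n)}}$. By induction on $d$ we may therefore assume that $A$ is irreducible.

Fix $N\ge1$ and apply Proposition~\ref{norms} with $t=N^{-1/2}$. Let $\tilde A$ be the cocycle $A$ written in orthonormal bases for the new norms. Then $\tilde A\in\Cc_d(M')$ with $M'=M'(d,M)$, and $L(\tilde A)=L(A)$. Consider the additive sequence
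\[
G_n=nL(A)-\log\norm{\tilde A^{(n)}v}.
\]
By \eqref{grow} and Theorem~\ref{upper} for $\tilde A$, for every $z$,
\[
\EE_ze^{-tG_N}\ge c,\qquad \EE_ze^{-2tG_N}\le\EE_xe^{2\mm_N(\tilde A)/\sqrt N}\le C.
\]
The Paley--Zygmund inequality gives $\Pp_z[G_N\le C\sqrt N]\ge2\theta$, with $\theta=\theta(d,M)>0$. Moreover $G_N^*\le G_N+\mm_N(\tilde A)$, and $\Pp_x[\mm_N(\tilde A)>C\sqrt N]\le\theta$ for a suitable $C$. So $\Pp_z[G_N^*>C\sqrt N]\le1-\theta$. By Lemma~\ref{restart} there is $\kappa=\kappa(d,M)>0$ with
\[
\EE_ze^{\kappa G_n/\sqrt N}\le2^{1+n/N}\qquad\text{for all $n$ and $z$}.
\]

We return to the standard norm. Put $m_y=\max_{\norm u=1}\norm u_y$. By \eqref{bounded}, $m_{\sigma^+}\le Cm_{\sigma^-}$, so all the $m_y$ are comparable. If $u$ attains $m_x$, then
\[
\norm{A^{(n)}u}_{x_n}\big/\norm u_x\le (m_{x_n}/m_x)\norm{A^{(n)}}\le C\norm{A^{(n)}}.
\]
For this initial direction, $\xi:=nL(A)-\log\norm{A^{(n)}}\le G_n+C$. Hence $\EE_xe^{\kappa\xi/\sqrt N}\le C2^{n/N}$. The variable $\xi$ does not depend on $N$, and Lemma~\ref{gauss} completes the proof.
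\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:ldt}]
For $j=1$, Theorems~\ref{upper} and~\ref{lower} give the bound $Ce^{-c\ep^2n}$. For general $j$ we use $s_j(g)=\norm{\wedge^jg}/\norm{\wedge^{j-1}g}$ and $\wedge^jA\in\Cc_{\binom dj}(M^j)$. Finally, $\min\{1,Ce^{-u}\}\le2e^{-u/\log_2C}$ for $C\ge2$, so we may take $C=2$ after decreasing $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cont}]
(a) Put $\ell=\log(1/\delta)$. Since $|L_j|\le\log M$ and $\gamma\le2\log M$, we may assume that $\ell$ is large.

\emph{The logarithmic modulus.} Let $N=\lfloor c_1\ell^2\rfloor$ with $c_1=c_1(d,M)$ small. By Theorems~\ref{thm:ldt} and~\ref{upper}, with positive probability the three quantities
\[
\mm_N(A),\qquad\big|\log\norm{A^{(N)}}-NL(A)\big|,\qquad\big|\log\norm{B^{(N)}}-NL(B)\big|
\]
are all at most $\ell/8$. Lemma~\ref{perturb} then gives $N|L(A)-L(B)|\le\ell/4+1$. Applying this to all exterior powers, we obtain
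\begin{equation}\label{logmod}
|L_j(A)-L_j(B)|\le C/\ell\qquad(1\le j\le d).
\end{equation}
This proves \eqref{modulus} when $\gamma\ell$ is bounded. So assume that $\gamma\ell$ is large. By \eqref{logmod}, both $A$ and $B$ then have gap at least $\gamma/2$. Put $m=\lceil\ell/\gamma\rceil$, so that $m\le2\ell/\gamma\le\ell^2$. Let $a_n(A)$ be the mean of $\log\norm{A^{(n)}}$ for the stationary chain.

\emph{Approximation at scale $m$.} We use the three matrix case of the Avalanche Principle \cite{GS,DKbook}. For invertible $X,Y,Z$ put
\[
\Xi=\log\frac{\norm{XYZ}\,\norm Y}{\norm{XY}\,\norm{YZ}},\qquad \zeta=\frac{s_2(Y)\norm X\norm Y\norm Z}{\norm{XY}\,\norm{YZ}}.
\]
If $\zeta\le\frac1{10}$, then $|\Xi|\le8\zeta$. To see this, let $Y_0$ be the best rank one approximation of $Y$. Then $\norm{Y-Y_0}=s_2(Y)$ and $\norm{XY_0Z}\norm Y=\norm{XY_0}\norm{Y_0Z}$. The ratios $\norm{XY_0}/\norm{XY}$ and $\norm{Y_0Z}/\norm{YZ}$ lie in $[1-\zeta,1+\zeta]$, and $e^\Xi$ differs from their product by at most $\zeta$.

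For $k\ge1$, let $Z,Y,X$ be consecutive blocks of the cocycle $A$, of lengths $m,km,m$. Then
\[
\EE\,\Xi=a_{(k+2)m}(A)-2a_{(k+1)m}(A)+a_{km}(A),
\]
and $\EE\,\Xi^2\le Ckm$ by Theorem~\ref{thm:ldt}. By the same theorem, outside an event of probability $Ce^{-c\gamma^2km}$, the logarithm of each of the six factors of $\zeta$ is within $\gamma km/24$ of the corresponding length times exponent. In that case $\zeta\le e^{-\gamma km/4}\le e^{-k\ell/4}$. The Cauchy--Schwarz inequality gives $|\EE\,\Xi|\le C\sqrt{km}\,e^{-ck\gamma\ell}$.

The increments $a_{(k+1)m}(A)-a_{km}(A)$ thus converge, necessarily to $mL(A)$. Summing over $k$,
\begin{equation}\label{approx}
|a_{2m}(A)-a_m(A)-mL(A)|\le C\sqrt m\,e^{-c\gamma\ell}.
\end{equation}
The same holds for $B$.

\emph{Comparison at scale $m$.} For $n\in\{m,2m\}$ let $\xi=\log\norm{A^{(n)}}-\log\norm{B^{(n)}}$. By Theorem~\ref{thm:ldt} and \eqref{logmod}, $\EE\xi^2\le Cm+Cm^2/\ell^2\le Cm$. Both path conditions in Lemma~\ref{perturb} hold outside an event of probability $Ce^{-c\ell^2/m}\le Ce^{-c\gamma\ell}$, and then $|\xi|\le2e^{-3\ell/8}$. Therefore $|a_n(A)-a_n(B)|\le C\sqrt m\,e^{-c\gamma\ell}$. Together with \eqref{approx}, this gives
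\[
|L(A)-L(B)|\le\frac{C}{\sqrt m}\,e^{-c\gamma\ell}\le\frac C\ell\sqrt{\gamma\ell}\;e^{-c\gamma\ell}\le\frac C\ell\,e^{-c\gamma\ell/2},
\]
which is \eqref{modulus}. The statement on $L_1+\dots+L_j$ follows by passing to $\wedge^jA$, whose first gap is $L_j(A)-L_{j+1}(A)$.

(b) Put $\rho=\max|p_\sigma-p'_\sigma|$, and let primes refer to the weights $p'$. For every vertex $x$,
\[
\sum_{\sigma^-=x}\frac{(p'_\sigma)^2}{p_\sigma}=1+\sum_{\sigma^-=x}\frac{(p'_\sigma-p_\sigma)^2}{p_\sigma}\le e^{M^2\rho^2}.
\]
By Cauchy--Schwarz, $\Pp'_x(\Omega)^2\le e^{nM^2\rho^2}\Pp_x(\Omega)$ for any event $\Omega$ that depends on the first $n$ edges. Let $0<\ep<|L_j-L_j'|$ and let $\Omega$ be the deviation event in Theorem~\ref{thm:ldt}. Then $\Pp'_x(\Omega)\to1$ as $n\to\infty$, while $\Pp_x(\Omega)\le2e^{-c\ep^2n}$. Hence $c\ep^2\le M^2\rho^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ids}]
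The Thouless formula for ergodic block Jacobi operators \cite{CS} states that
\[
u(E):=\frac1m\sum_{j\le m}L_j(E)=\int\log|E-E'|\,d\dos(E')-\frac1m\EE\log|\det W_0|\qquad(E\in\C).
\]
For real $E$ it gives
\begin{equation}\label{thouless}
u(E+ir)-u(E)=\frac12\int\log\Big(1+\frac{r^2}{(E-E')^2}\Big)d\dos(E')\ge\frac{\log2}2\,\dos([E-r,E+r]).
\end{equation}
Since $\dos$ has compact support, we may restrict $E$ to a bounded interval. For real $E$ the transfer matrices are symplectic, so $L_m(E)-L_{m+1}(E)=2L_m(E)$. Now apply Theorem~\ref{thm:cont}(a) to the left side of \eqref{thouless}. The last assertion follows from the continuity of $L_m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
(a) Write $B=B^{\gamma,\delta}$, $\delta=e^{-\ell}$ and $m=\lfloor\min\{\ell^2,\ell/\gamma\}\rfloor$. Then $m\ge19\ell$, $\gamma m\le\ell$ and $\ell^2/m\le2(1+\gamma\ell)$. The matrices are positive, so the upper left entry of their products is supermultiplicative. This entry of $B^{(m+2)}$ is at least $\max\{1,\delta^2e^{\xi-\gamma m}\}$, where $\xi$ is a sum of $m$ independent signs. Consequently
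\[
(m+2)L_1(B)\ge\EE(\xi-3\ell)^+\ge\ell\,\Pp[\xi\ge4\ell]\ge c\,\ell\,e^{-C\ell^2/m}.
\]
The last step is the standard binomial estimate $\Pp[\xi\ge r]\ge ce^{-Cr^2/m}$ for $0\le r\le m/4$. Since $m+2\le2\ell^2$ and $L_1(B^{\gamma,0})=0$, the claim follows.

(b) Fix a large integer $k$ and let $\eta=2^{-k}$. Constants may now depend on $k$, but not on $n$. Using the three coordinates of $[0,1]^3$, define independent variables $w,a,b$. The variable $w$ equals $\frac12$ with probability $\frac23$, and $2$ otherwise. Each of $a,b$ equals $\eta$ with probability $1/n$, and $0$ otherwise. Put
\[
A=-\begin{bmatrix}w^{-1}&0\\0&w\end{bmatrix},\qquad
B^E=A\begin{bmatrix}1&E-b\\0&1\end{bmatrix}\begin{bmatrix}1&0\\a-E&1\end{bmatrix},\qquad B=B^0.
\]
Then $L_1(A)=\frac13\log2>0.23$, and $B^E$ is uniformly close to $A$ when $\eta$ and $|E|$ are small.

Consider the word of $k+1$ symbols in which $w=2$ throughout, the first symbol has $a=\eta$, the last has $b=\eta$, and all other values of $a,b$ vanish. Its first $k$ matrices send $(1,0)$ to $\pm(\eta,1)$. So its product $G$ sends $(1,0)$ to $\pm(0,2)$.

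Let $\Omega$ be the following event on $n$ consecutive symbols. The word starts at position $\lfloor n/2\rfloor$, and all other values of $a,b$ vanish. The products before and after the word are $\pm J^{s}$ and $\pm J^{s'}$, where $J=\mathrm{diag}(2,\frac12)$ and $s,s'$ are within $n/200$ of $n/6$. By the law of large numbers, $\Pp(\Omega)\ge cn^{-2}$ for large $n$.

Since $G_{11}=0$, on $\Omega$ we have $\norm{B^{(n)}}=\norm{J^{s'}GJ^s}\le C2^{n/100}$, so $\frac1n\log\norm{B^{(n)}}<0.01$. On the other hand, with probability tending to $e^{-2}$, all values of $a,b$ vanish and $\frac1n\log\norm{B^{(n)}}>0.22$. Whatever the value of $L_1(B)$, one of these two events is a deviation of size greater than $\frac1{10}$. This proves the first inequality.

For the other two we use Halperin's trial function argument, as in \cite{ST,DKS}. The $B^E$ are the two-step transfer matrices of the Jacobi operator $H$ which maps the sequence $\psi=(\ldots,f_i,g_i,f_{i+1},\ldots)$ to the sequence with entries
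\[
w_{i-1}g_{i-1}+a_if_i+g_i,\qquad f_i+b_ig_i+w_if_{i+1}.
\]
They act on the vectors $(f_i,w_{i-1}g_{i-1})$. On $\Omega$, take the solution of $H\psi=0$ for which this vector is $(1,0)$ at the start of the word. At the two ends of the $n$ symbols the vector equals $\pm(2^{-s},0)$ and $\pm(0,2^{1-s'})$. Cut $\psi$ off outside the corresponding $2n$ sites. Then $\norm\psi\ge1$, the sequence $H\psi$ is supported on the two adjacent sites, and $\norm{H\psi}\le r:=2^{-n/7}$.

Partition $\Z$ into intervals of $n$ symbols. Those on which $\Omega$ occurs give trial functions with disjoint supports, whose images under $H$ also have disjoint supports. So $\norm{H\psi}\le r\norm\psi$ on their span. By the min-max principle and the law of large numbers, the density of states of $H$ satisfies $\dos([-r,r])\ge\Pp(\Omega)/(2n)\ge cn^{-3}$.

By the Thouless formula, $u(E)=\frac12L_1(B^E)$ is the logarithmic potential of $\dos$ up to a constant. Hence \eqref{thouless} and the Poisson formula give
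\[
cn^{-3}\le u(ir)-u(0)=\frac1\pi\int_\R\frac{r\,(u(E)-u(0))}{E^2+r^2}\,dE.
\]
Since $0\le u(E)\le C\log(2+|E|)$, the range $|E|>\sqrt r$ contributes at most $C\sqrt r$. So for large $n$ there is a real $E$ with $|E|\le2^{-n/14}$ and $u(E)-u(0)\ge cn^{-3}/2$. We take $B'=B^E$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} R.~Aoun and C.~Sert, \emph{Random walks on hyperbolic spaces: concentration inequalities and probabilistic Tits alternative}, arXiv:2101.08222.

\bibitem{AEV} A.~Avila, A.~Eskin and M.~Viana, \emph{Continuity of the Lyapunov exponents of random matrix products}, arXiv:2305.06009.

\bibitem{BSTV} A.~C.~Barreto, A.~S\'anchez, E.~H.~Y.~Tall and M.~Viana, \emph{H\"older regularity of the top Lyapunov exponent for random matrix products with low-dimensional equator}, arXiv:2610.17153.

\bibitem{Ba} P.~G.~Barrientos, \emph{Pointwise H\"older continuity of Lyapunov exponents of random matrix products}, arXiv:2610.12698.

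\bibitem{BM} P.~G.~Barrientos and D.~Malicet, \emph{Limit theorems for random matrix products with a simple top Lyapunov exponent}, arXiv:2610.12678.

\bibitem{BB} O.~Becker and E.~Breuillard, \emph{Uniform spectral gaps, non-abelian Littlewood--Offord and anti-concentration for random walks}, arXiv:2512.15364.

\bibitem{Bo} J.~Bochi, \emph{Inequalities for numerical invariants of sets of matrices}, Linear Algebra Appl. \textbf{368} (2003).

\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F.~Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem{BV} C.~Bocker-Neto and M.~Viana, \emph{Continuity of Lyapunov exponents for random two-dimensional matrices}, Ergodic Theory Dynam. Systems \textbf{37} (2017).

\bibitem{CS} J.~Chapman and G.~Stolz, \emph{Localization for random block operators related to the XY spin chain}, Ann. Henri Poincar\'e \textbf{16} (2015).

\bibitem{DH} B.~Derrida and H.~J.~Hilhorst, \emph{Singular behaviour of certain infinite products of random $2\times2$ matrices}, J. Phys. A \textbf{16} (1983).

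\bibitem{DKbook} P.~Duarte and S.~Klein, \emph{Lyapunov exponents of linear cocycles: continuity via large deviations}, Atlantis Press, 2016.

\bibitem{DK} P.~Duarte and S.~Klein, \emph{Large deviations for products of random two dimensional matrices}, Comm. Math. Phys. \textbf{375} (2020); arXiv:1810.08194.

\bibitem{DKS} P.~Duarte, S.~Klein and M.~Santos, \emph{A random cocycle with non H\"older Lyapunov exponent}, Discrete Contin. Dyn. Syst. \textbf{39} (2019).

\bibitem{Fu} H.~Furstenberg, \emph{Noncommuting random products}, Trans. Amer. Math. Soc. \textbf{108} (1963).

\bibitem{GGG} G.~Genovese, G.~Giacomin and R.~L.~Greenblatt, \emph{Singular behavior of the leading Lyapunov exponent of a product of random $2\times2$ matrices}, Comm. Math. Phys. \textbf{351} (2017).

\bibitem{GG} G.~Giacomin and R.~L.~Greenblatt, \emph{Lyapunov exponent for products of random Ising transfer matrices: the balanced disorder case}, ALEA \textbf{19} (2022).

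\bibitem{GS} M.~Goldstein and W.~Schlag, \emph{H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions}, Ann. of Math. \textbf{154} (2001).

\bibitem{GL} Y.~Guivarc'h and \'E.~Le Page, \emph{Spectral gap properties for linear random walks and Pareto's asymptotics for affine stochastic recursions}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{52} (2016).

\bibitem{LP82} \'E.~Le Page, \emph{Th\'eor\`emes limites pour les produits de matrices al\'eatoires}, Lecture Notes in Math. \textbf{928}, Springer, 1982.

\bibitem{LP89} \'E.~Le Page, \emph{R\'egularit\'e du plus grand exposant caract\'eristique des produits de matrices al\'eatoires ind\'ependantes et applications}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{25} (1989).

\bibitem{LV} Y.~Liu and M.~Viana, \emph{Regularity of Lyapunov exponents at one-point Lyapunov spectra: the semisimple case}, arXiv:2605.16718.

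\bibitem{MV} E.~Malheiro and M.~Viana, \emph{Lyapunov exponents of linear cocycles over Markov shifts}, Stoch. Dyn. \textbf{15} (2015).

\bibitem{Pe} Y.~Peres, \emph{Analytic dependence of Lyapunov exponents on transition probabilities}, Lecture Notes in Math. \textbf{1486}, Springer, 1991.

\bibitem{Ri} K.~Ribet, \emph{A modular construction of unramified $p$-extensions of $\mathbb Q(\mu_p)$}, Invent. Math. \textbf{34} (1976).

\bibitem{ST} B.~Simon and M.~Taylor, \emph{Harmonic analysis on $\SL(2,\R)$ and smoothness of the density of states in the one-dimensional Anderson model}, Comm. Math. Phys. \textbf{101} (1985).

\bibitem{Ta} E.~H.~Y.~Tall, \emph{Log-H\"older continuity at zero Lyapunov gap for finite state Markov $\GL(2)$-cocycles}, arXiv:2608.22157.

\bibitem{TV} E.~H.~Y.~Tall and M.~Viana, \emph{Moduli of continuity for the Lyapunov exponents of random $\GL(2)$-cocycles}, Trans. Amer. Math. Soc. \textbf{373} (2020).

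\end{thebibliography}

\end{document}
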